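# The sharp Nikolskii inequality for every exponent and every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the extremal problem for the $L^p\to L^\infty$ Nikolskii inequality with spectrum in a ball of $\mathbb R^m$, for all $0<p<\infty$ and all $m$. The sharp constant and all extremal functions are expressed through the conformal map onto an explicit comb domain. We deduce the monotonicity conjecture of Brevig, Chirre, Ortega-Cerdà and Seip, in every dimension. We also obtain dimension-free two-sided bounds, and two-term asymptotics as $m\to\infty$ whose case $p=1$ was conjectured by Gorbachev. Finally, we prove Ganzburg's conjecture on limits of Bernstein–Nikolskii constants.

## 1. Introduction

Let $V\subset\mathbb R^m$ be an origin-symmetric convex body. Let $PW^p(V)$ be the space of bounded functions in $L^p(\mathbb R^m)$ with spectrum in $V$; these are entire functions of exponential type. The Nikolskii constant is
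$$C_p(V)=\sup_{0\ne f\in PW^p(V)}\|f\|_\infty^p/\|f\|_p^p,\qquad 0<p<\infty .$$
It governs the asymptotics of the sharp constants for trigonometric and spherical polynomials, by theorems of Levin and Lubinsky [LL], Ganzburg and Tikhonov [GT], Dai, Gorbachev and Tikhonov [DGT1], and Ganzburg [G]. These theorems leave open the value of $C_p(V)$.

Plancherel's theorem gives $C_2(V)=|V|/(2\pi)^m$. For the unit ball $B^m$, define $\Lambda_m(p)$ by
$$C_p(B^m)=\Lambda_m(p)\Big(\frac p2\Big)^m\frac{|B^m|}{(2\pi)^m},\qquad\text{so that }\Lambda_m(2)=1 .$$

### Previous results

* Nessel and Wilmes [NW] proved $C_p(V)\le\lceil p/2\rceil^m|V|/(2\pi)^m$. The underlying "power trick" $f\mapsto f^k$ gives $\Lambda_m(kp)\le\Lambda_m(p)$ for positive integers $k$.
* Brevig, Chirre, Ortega-Cerdà and Seip [BCOS] posed the **monotonicity conjecture**: $\Lambda_1(p)$, which is $2\mathscr C_p/p$ in their notation, is strictly decreasing on $(0,\infty)$. They proved $\Lambda_1(p)<1$ for $p>2$. Instanes [I] improved their bound, and the analogous inequality for polynomials on the circle was proved in [BGOS].
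* For $p=1$, following Hörmander and Bernhardsson [HB], the extremal function was characterized by differential equations in [BORS] for $m=1$ and in [GRR], [Go1] for all $m$.
* Improving the estimates of [DGT2], Gorbachev [Go2] proved $\Lambda_m(1)\to\pi/2$. He conjectured that $\Lambda_m(1)=\pi/2-c_*m^{-1/3}(1+o(1))$ for some $c_*>0$, numerically about $0.8$.
* For $m=1$ and $1<p<\infty$, Bondarenko, Ortega-Cerdà and Seip [BOS] found the asymptotics of the zeros of the extremal function and expressed the constant through those zeros. They also announce a different method, which gives uniqueness for $m=1$, $p<1$. I have not seen that work, and it may overlap with the case $m=1$ of Theorem 1.

### New results

Write $z=x+iy$ and $\zeta=\alpha+i\beta$, and let $\mathbb H$ be the upper half-plane. Put $a=(m+1)\pi/2$. Define a *tooth* and a *comb domain* by
$$K=\{|\alpha|<\pi/2,\ \beta\le\log\cos\alpha\},\qquad 
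\Omega_{m,p}=\mathbb C\setminus\bigcup_{n\ge0}\big(K\pm(a+np\pi)\big).$$
The teeth are disjoint for $p\ge1$ and overlap for $p<1$.

**Theorem 1.** Let $m\ge1$ and $0<p<\infty$. There is a unique conformal map $\Psi$ of $\mathbb H$ onto $\Omega_{m,p}$ that takes $i(0,\infty)$ onto $i\mathbb R$ and satisfies $\Psi(iy)\sim iy$ as $y\to\infty$. The limit $\kappa=\lim_{y\downarrow0}y\,e^{i\Psi(iy)/m}$ exists, and
$$C_p(B^m)=\frac{2p^m}{\pi m|B^m|\,\kappa^m}.$$
The extremal functions are exactly the nonzero multiples of $\varphi(p|x-x_0|)$, $x_0\in\mathbb R^m$. Here $\varphi$ is the even entire function with $\varphi(0)=1$ determined by
$$\varphi(z)^p=m\kappa^m\Big(\frac iz\Big)^{m+1}\frac{e^{-i\Psi(z)}}{\Psi'(z)},\qquad z\in\mathbb H. \tag{1}$$
Its zeros are real and simple.

Next put
$$c(p)=2^{1-p}\sqrt\pi\,\frac{\Gamma(1+p/2)}{\Gamma((1+p)/2)} .$$
Thus $c(0+)=2$, $c(1)=\pi/2$, $c(2)=1$ and $c(4)=1/3$.

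**Theorem 2.** For all $m\ge1$ and $0<p<q<\infty$,
$$1<\frac{\Lambda_m(p)}{\Lambda_m(q)}<\frac{c(p)}{c(q)} .$$

The left inequality for $m=1$ is the monotonicity conjecture. Taking one exponent equal to $2$ gives, in every dimension,
$$1<\Lambda_m(p)<c(p)<2\quad(p<2),\qquad c(p)<\Lambda_m(p)<1\quad(p>2).$$

**Theorem 3.** There is a strictly decreasing function $\gamma$ on $(0,\infty)$, with $\gamma(2)=0$, such that for every fixed $p$,
$$\Lambda_m(p)=c(p)\big(1-\gamma(p)\,m^{-1/3}+o(m^{-1/3})\big),\qquad m\to\infty .$$

The case $p=1$ is the expansion conjectured by Gorbachev, with $c_*=\frac\pi2\gamma(1)>0$. We do not evaluate $c_*$ numerically.

One has $C_p(AV)=|\det A|\,C_p(V)$ for invertible linear $A$, and $C_p(V_1\times V_2)=C_p(V_1)C_p(V_2)$. Hence Theorem 1 gives the constant for all products of ellipsoids, including cubes, and $C_p(V)/p^m$ is strictly decreasing for these bodies. In particular, for them the ceiling in the Nessel–Wilmes inequality can be removed when $p\ge2$.

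The last result holds for every $V$. Let $D$ be a homogeneous differential operator of order $N\ge0$ with constant coefficients. For $0<p\le q\le\infty$ put
$$E=\sup_{0\ne f\in PW^p(V)}\frac{\|Df\|_q}{\|f\|_p},\qquad 
P_\lambda=\lambda^{-N-m/p+m/q}\sup_{T\neq0}\frac{\|DT\|_{L^q([-\pi,\pi]^m)}}{\|T\|_{L^p([-\pi,\pi]^m)}},$$
where $T$ runs over trigonometric polynomials with spectrum in $\lambda V$. Ganzburg [G, Theorems 1.2 and 1.3] proved $E\le\liminf P_\lambda$, and $E=\lim P_\lambda$ when $q=\infty$. We prove his Conjecture 1.6.

**Theorem 4.** $\lim_{\lambda\to\infty}P_\lambda=E$ for all $V$, $D$ and $0<p\le q\le\infty$.

**Sources of ideas.** The variations in Lemma 5 follow [HB] and [BCOS], where simplicity of the zeros is proved for $m=1$, $p\ge1/2$. Lemma 6 is in the spirit of the Pearson equation for semiclassical orthogonal polynomials. Comb maps are classical in uniform approximation; see [EY]. Restriction to lines through the origin is used as in [BK]. Lemma 7 is a moving-plane argument.

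Throughout, $\operatorname{Log}$ is the principal logarithm. We use the maximum principle for bounded subharmonic functions with the boundary point $\infty$ disregarded.

## 2. Proof of Theorem 1

Consider the one-dimensional problem
$$W=\inf I(f),\qquad I(f)=\int_{\mathbb R}|f(x)|^p|x|^{m-1}dx, \tag{2}$$
over entire $f$ of exponential type at most $1/p$ with $f(0)=1$. We do not assume that $f$ is even.

If $I(f)<\infty$, then $f\in L^p(\mathbb R)$. By the one-dimensional Nikolskii inequality, $f$ is bounded on $\mathbb R$ and
$$\|f\|_\infty^p\le C\|f\|_p^p\le C\big(2\varepsilon\|f\|_\infty^p+\varepsilon^{1-m}I(f)\big).$$
Taking $\varepsilon$ small gives $\|f\|_\infty^p\le C'I(f)$. Since $|f(z)|\le\|f\|_\infty e^{|y|/p}$, Montel's theorem and Fatou's lemma show that a minimizer exists.

Let $\varphi$ be any minimizer, and define the probability density
$$\rho(x)=W^{-1}|\varphi(x)|^p|x|^{m-1}.$$

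**Lemma 5.** The function $\varphi$ is real on $\mathbb R$ and has type exactly $1/p$. Its zeros are real and simple, and each zero $t$ satisfies
$$\int_{\mathbb R}\frac{x\rho(x)}{x-t}\,dx=0. \tag{3}$$

*Proof.* If $\varphi$ were not real, $\frac12(\varphi(z)+\overline{\varphi(\bar z)})$ would have smaller $I$. If its type were smaller than $1/p$, then $\varphi(rz)$ would be a better competitor for some $r>1$. If $\tau$ were a nonreal zero, multiplication by $1-\varepsilon z^2/((z-\tau)(z-\bar\tau))$ would decrease $I$ for small $\varepsilon>0$.

Let $t$ be a real zero of multiplicity $k$, and put $s=kp$. Let $\nu$ be the image of $\rho\,dx$ under $\xi=x/(x-t)$. The density of $\nu$ is asymptotic to $C|\xi|^{-2-s}$ as $|\xi|\to\infty$, with $C>0$.

Suppose $k\ge2$. Then $(1-\varepsilon^2\xi^2)\varphi$ is admissible, so
$$\Delta(\varepsilon):=\int j(\varepsilon\xi)\,d\nu(\xi)\ge0,\qquad j(u)=|1-u^2|^p-1 .$$
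We contradict this in each of three cases.

* If $s>1$, both $\xi^2$ and $|\xi|^{2p}$ are $\nu$-integrable. Dominated convergence gives $\varepsilon^{-2}\Delta\to-p\int\xi^2d\nu<0$.
* If $s=1$, then $p\le1/2$. So $j(u)\le-pu^2$ for $|u|\le1$, and $j(u)\le|u|$ otherwise. Hence $\Delta\le-C'\varepsilon^2\log(1/\varepsilon)+O(\varepsilon^2)<0$ for small $\varepsilon$.
* If $s<1$, scaling and the substitution $v=1/u$ give
$$\varepsilon^{-1-s}\Delta\to C\int_{\mathbb R} j(u)|u|^{-2-s}du=C\int_{\mathbb R}\big(|v^2-1|^p|v|^{(k-2)p}-|v|^s\big)dv .$$
By the arithmetic–geometric mean inequality, the last integral is strictly less than $\frac1k\int_{\mathbb R}(|v-1|^s+|v+1|^s-2|v|^s)\,dv$. This integral is $0$, since its truncation to $[-r,r]$ is $O(r^{s-1})$.

Thus $k=1$. The function $(1+\varepsilon\xi)\varphi$ is admissible for all real $\varepsilon$, and $|\xi|$ and $|\xi|^p$ are $\nu$-integrable. Differentiating $\int|1+\varepsilon\xi|^pd\nu$ at $\varepsilon=0$ gives (3). ∎

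We use two standard facts about real entire functions of exponential type that are bounded on $\mathbb R$ and have only real zeros [L, Lectures 16–17]. First, since its type is positive, $\varphi$ has infinitely many zeros on each half-axis. Label them $\dots<t_{-1}<0<t_1<\dots$ and set $t_0=0$. Second, $\log|\varphi(x)|/(1+x^2)$ is integrable, and in $\mathbb H$ the function $\log|\varphi|$ equals $y/p$ plus the Poisson integral of its boundary values. Differentiating,
$$\frac{\varphi'(z)}{\varphi(z)}=-\frac ip+\frac1{\pi i}\int_{\mathbb R}\frac{\log|\varphi(u)|}{(u-z)^2}\,du .$$
Hence the function $g(z)=(m-1)/z+p\varphi'(z)/\varphi(z)$, which equals $\rho'/\rho$ on $\mathbb R$, satisfies
$$|g(z)|\le C(1+|z|^2)/y^2,\qquad g(iy)\to-i\quad(y\to\infty). \tag{4}$$

For $z\in\mathbb H$ define
$$M(z)=i\int_{\mathbb R}\frac{\rho(u)}{z-u}\,du-\frac iz=\frac iz\int_{\mathbb R}\frac{u\rho(u)}{z-u}\,du .$$

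**Lemma 6.** $M'-gM=im/z^2$.

*Proof.* The density $\rho$ is locally Hölder continuous. So $M+i/z$ is continuous up to $\mathbb R$, and $\operatorname{Re}M=\pi\rho$ on $\mathbb R\setminus\{0\}$. By (3), $M(t_n)=0$ for $n\ne0$. Across each interval $(t_n,t_{n+1})$, the function $M$ continues analytically by
$$M(z)=2\pi\rho(z)-\overline{M(\bar z)},$$
where $\rho(z)$ is the analytic continuation of $\rho$ from that interval.

Put $Y=M'-gM-im/z^2$. On these intervals $\operatorname{Re}Y=\pi(\rho'-g\rho)=0$. By reflection, $Y$ extends holomorphically to $\mathbb C\setminus\{t_n:n\in\mathbb Z\}$.

Near $t_n\ne0$, the function $M$ and its continuations are $o(1)$. Cauchy's estimate gives $Y=o(|z-t_n|^{-1})$, so this singularity is removable. Near $0$, the function $M+i/z$ and its continuations are bounded. The terms of order $z^{-2}$ in $Y$ cancel, and $Y=O(1/|z|)$. Therefore $zY(z)$ is entire.

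The bounds $|M|\le2/y$, $|M'|\le2/y^2$ and (4) give $|zY(z)|\le C(1+|z|)^3/|y|^3$. The mean of $\log^+|zY|$ over $|z|=r$ is thus $O(\log r)$, so $zY$ is a polynomial. Finally, $yM(iy)\to0$ by dominated convergence. Together with (4), this gives $yY(iy)\to0$. Hence $Y=0$. ∎

### The conformal map

Put $H=z^2M$. Then
$$\operatorname{Re}H(z)=y\int_{\mathbb R}\frac{u^2\rho(u)}{|z-u|^2}\,du>0 .$$
Set $\kappa=(W/\pi)^{1/m}$, choose the branch of $\log\varphi$ in $\mathbb H$ that vanishes at $0$, and define
$$\Psi(z)=i(m+1)\operatorname{Log}(z/i)+ip\log\varphi(z)-i\operatorname{Log}\big(\kappa^mH(z)\big).$$
Lemma 6 says that $\Psi'=m/H$, and (1) follows. The map $\Psi$ has the following properties.

**(a)** $\operatorname{Re}\Psi'>0$ in $\mathbb H$ and on the intervals $(t_n,t_{n+1})$.

**(b)** For $n\ge0$ and $x\in(t_n,t_{n+1})$,
$$\Psi(x)=a+np\pi+s+i\log\cos s,\qquad s=\arg H(x)\in(-\pi/2,\pi/2).$$
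Indeed, $\arg\varphi(x)=-n\pi$ and $|H|\cos s=\pi x^2\rho$. On $(t_{-n-1},t_{-n})$ the same formula holds with $-a-np\pi$ in place of $a+np\pi$. By (a), $s$ increases on each interval.

**(c)** Near $t_n\ne0$, the derivative $(e^{i\Psi})'$ is $(z-t_n)^{-p}$ times a nonvanishing holomorphic function. This follows from (1).

**(d)** $\Psi(iy)\sim iy$ as $y\to\infty$. This follows from (4), because $\operatorname{Re}H>0$ implies $\operatorname{Log}H(iy)=O(\log y)$.

Moreover $H(z)\sim-iz$ at $0$, so
$$\Psi(z)=im\operatorname{Log}\frac z{i\kappa}+o(1),\qquad z\Psi'(z)\to im\qquad(z\to0). \tag{5}$$

We now show that $\Psi$ maps $\mathbb H$ conformally onto $\Omega=\Omega_{m,p}$. Integrating (a) along a segment gives
$$\operatorname{Re}\frac{\Psi(z)-\Psi(z')}{z-z'}>0, \tag{6}$$
so $\Psi$ is injective.

By (b), each interval is mapped into the boundary of the corresponding tooth. If $p\ge1$, then (c) gives $\operatorname{Im}\Psi\to-\infty$ at each $t_n\ne0$. If $p<1$, then $e^{i\Psi}$ has a finite limit there, and the limit is nonzero because $|e^{i\Psi}|\ge1$ on $\mathbb R$. In that case $\Psi$ is continuous at $t_n$, and $\Psi(t_n)$ is the point where the boundaries of the two adjacent teeth cross. In both cases, using (5) at the origin, the finite values of $\Psi$ on $\mathbb R$ trace $\partial\Omega$ exactly once.

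Next, $\Psi(z)\to\infty$ as $z\to\infty$. Otherwise choose $z_k\to\infty$ with $\Psi(z_k)$ bounded and $z_k/|z_k|\to e^{i\theta}$. By (6), $\operatorname{Re}(e^{-i\theta}\Psi)$ is then bounded above in $\mathbb H$. This contradicts (d) if $0<\theta<\pi$, and (b) if $\theta\in\{0,\pi\}$.

It follows that the domain $\Psi(\mathbb H)$ has boundary $\partial\Omega$. It meets $\Omega$ by (d), so it equals $\Omega$. The inverse map is continuous up to $\partial\Omega$ and analytic across its smooth arcs.

### Uniqueness and passage to $\mathbb R^m$

Two minimizers give two maps $\Psi_1,\Psi_2$ onto $\Omega$. The automorphism $\Psi_2^{-1}\circ\Psi_1$ of $\mathbb H$ matches the intervals in (b), so it fixes $0$ and $\infty$. By (d) it is the identity, and by (1) the minimizers coincide.

In particular $\varphi$ is even. Then $\Psi(-\bar z)=-\overline{\Psi(z)}$, so $\Psi$ takes $i(0,\infty)$ onto $i\mathbb R$. Any other map as in Theorem 1 differs from $\Psi$ by a dilation of $\mathbb H$, which the normalization forces to be trivial. By (5), $\kappa$ is the limit in the theorem.

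Let $f\in PW^p(B^m)$ be nonzero. It tends to $0$ at infinity, so after translating it and multiplying by a constant we may assume $f(0)=\|f\|_\infty=1$. For each unit vector $\omega$, the function $f_\omega(z)=f(z\omega/p)$ is admissible in (2). Therefore
$$\|f\|_p^p=\frac1{2p^m}\int_{S^{m-1}}I(f_\omega)\,d\omega\ge\frac{m|B^m|\,\pi\kappa^m}{2p^m}.$$
Equality forces $f_\omega=\varphi$ for almost every $\omega$, that is, $f(x)=\varphi(p|x|)$.

Conversely, $\varphi(p|x|)$ extends to an entire function because $\varphi$ is even. It has spectrum in $B^m$ by the Paley–Wiener theorem, since $|\operatorname{Im}\sqrt{z_1^2+\dots+z_m^2}|\le|\operatorname{Im}z|$. It equals $1$ at the origin and attains the bound above. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

Fix $m$ and write $\Psi_p,\kappa_p$ to show the dependence on $p$. By Theorem 1,
$$\Lambda_m(p)/\Lambda_m(q)=(\kappa_q/\kappa_p)^m. \tag{7}$$
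We cut the right half of the comb along the vertical ray above its first tooth. The left piece does not depend on $p$, and the right piece has an explicit conformal map. Cauchy's theorem on the two pieces will give an exact formula for $\log(\kappa_q/\kappa_p)$.

Move the tip of the first tooth to the origin, and put
$$U_p=\mathbb C\setminus\bigcup_{n\ge0}(K+np\pi),\qquad G_p=U_p\cap\{\alpha>-a\}.$$
The two pieces of $G_p$ are
$$L=\{-a<\alpha<0\}\setminus K,\qquad R_p=U_p\cap\{\alpha>0\}.$$
Let $\sigma=\partial K\cap\{\alpha<0\}$, oriented upward, and let $Q$ be the open first quadrant. Define
$$\ell_p(\zeta)=\operatorname{Log}\Psi_p^{-1}(\zeta+a),\qquad h_p=\operatorname{Im}\ell_p .$$
Then $h_p$ is harmonic in $G_p$, with $0<h_p<\pi/2$. It equals $\pi/2$ on $\{\alpha=-a\}$ and $0$ on $\partial U_p$. Along $\sigma$, the function $\ell_p$ is real and increasing.

Uniformly in $\overline L$ we have
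$$\ell_p(\zeta)=\log\kappa_p+\frac{i\pi}2-\frac{i(\zeta+a)}m+o(1),\qquad \ell_p'(\zeta)\to-\frac im\qquad(\beta\to-\infty), \tag{8}$$
$$\ell_p(\zeta)=\operatorname{Log}(i\beta)+o(1),\qquad \ell_p'(\zeta)=O(1/\beta)\qquad(\beta\to+\infty). \tag{9}$$
Here (8) is the inverse form of (5). For (9), use (d) and the fact that $\ell_p$ is holomorphic with bounded imaginary part in all of $\mathbb H$.

**Lemma 7.** $\frac d{d\beta}\ell_p(i\beta)\in Q$ for every $\beta>0$.

*Proof.* The derivative equals $-\partial_\alpha h_p+i\,\partial_\beta h_p$.

For $t>0$ we have $G_p+it\subset G_p$. The bounded harmonic function $h_p(\zeta+it)-h_p(\zeta)$ is nonnegative on $\partial G_p$, hence in $G_p$. Thus the harmonic function $\partial_\beta h_p$ is nonnegative. It is not identically zero, so it is positive.

If $\zeta\in G_p$ and $0<\alpha<a$, then $-\bar\zeta\in L$. On this domain consider the bounded harmonic function $h_p(-\bar\zeta)-h_p(\zeta)$. It vanishes on $\alpha=0$, is nonnegative on the teeth, and is positive on $\alpha=a$. So it is positive inside, and Hopf's lemma gives $-2\partial_\alpha h_p(i\beta)>0$. ∎

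**Lemma 8.** There is a conformal map $F_p$ of $\mathbb H$ onto $\mathbb C\setminus\bigcup_{n\in\mathbb Z}(K+np\pi)$ that is analytic at $0$ and satisfies $F_p(0)=0$, $F_p(Q)=R_p$, and
$$F_p(z)=z+i\log\frac{c(p)}2+O(e^{-2y/p})\qquad(y\to\infty). \tag{10}$$
Moreover $F_p(iy)=ib_p(y)$ with $b_p$ real, and $b_p'>b_q'>0$ whenever $p<q$.

*Proof.* Put $\omega=e^{2iz/p}$ and $v(z)=\cos^p(z/p)=2^{-p}e^{-iz}(1+\omega)^p$. Define
$$J(z)=\int_0^\infty\frac{v(z)}{v(z+it)}\,dt=\int_0^\infty e^{-t}\Big(\frac{1+\omega}{1+\omega e^{-2t/p}}\Big)^pdt .$$
As a function of $\omega$, this is holomorphic in the unit disc, continuous on its closure, and equal to $1$ at $\omega=0$. Its value at $z=0$ is the beta integral
$$A_p=\int_0^\infty\cosh^{-p}(t/p)\,dt=2^{p-1}c(p).$$
Since $(J/v)'=i/v$, we have $\operatorname{Re}J(x)=A_pv(x)>0$ for $|x|<p\pi/2$. By the maximum principle in the $\omega$-disc, $\operatorname{Re}J>0$ in $\mathbb H$.

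Set $F_p=i\log v-i\operatorname{Log}(J/A_p)$. Then (10) holds, and
$$F_p'=1/J,\qquad (e^{iF_p})'=i/(A_pv),\qquad F_p(z+p\pi)=F_p(z)+p\pi .$$
For $|x|<p\pi/2$ we have $F_p(x)=s+i\log\cos s$ with $s=\arg J(x)$. These are properties (a)–(d) for the periodic comb, so the argument of Section 2 identifies the image. The symmetry $F_p(-\bar z)=-\overline{F_p(z)}$ gives $F_p(Q)=R_p$.

Finally,
$$\frac1{b_p'(y)}=J(iy)=\int_0^\infty\exp\Big(-\int_y^{y+t}\tanh\frac up\,du\Big)dt$$
is strictly increasing in $p$. ∎

Fix $p<q$, and put
$$\psi=b_p\circ b_q^{-1},\qquad \delta=\log\frac{c(p)}{c(q)} .$$
By Lemma 8, $b_p-b_q$ increases strictly from $0$ to $\delta$. Together with (10), this gives
$$\beta<\psi(\beta)<\beta+\delta\quad(\beta>0),\qquad \beta+\delta-\psi(\beta)=O(e^{-2\beta/q}). \tag{11}$$

**Lemma 9 (comparison identity).** For every $\tau\ge0$,
$$\frac\pi2\Big(\frac\tau m-\log\frac{\kappa_q}{\kappa_p}\Big)=\int_\sigma h_p(\zeta+i\tau)\,|\ell_q'(\zeta)|\,|d\zeta|+\operatorname{Im}\int_0^\infty\big[\ell_p(i\beta+i\tau)-\ell_p(i\psi(\beta))\big]\,d\ell_q(i\beta). \tag{12}$$

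*Proof. The left piece.* Integrate $[\ell_p(\zeta+i\tau)-\ell_q(\zeta)]\,d\ell_q(\zeta)$ around the boundary of $L\cap\{|\beta|<r\}$. Take imaginary parts and let $r\to\infty$.

On $\alpha=-a$ the form is real. The top side contributes $o(1)$, by (9). On the bottom side, by (8), the bracket tends uniformly to $\tau/m-\log(\kappa_q/\kappa_p)$, while $\ell_q'$ is bounded and $\int d\ell_q\to-i\pi/2$. Along $\sigma$, the function $\ell_q$ is real and increasing. Hence the left side of (12) equals
$$\int_\sigma h_p(\zeta+i\tau)|\ell_q'||d\zeta|+\operatorname{Im}\int_0^\infty\big[\ell_p(i\beta+i\tau)-\ell_q(i\beta)\big]d\ell_q(i\beta). \tag{13}$$

*The right piece.* Put $\tilde\ell_p=\ell_p\circ F_p$ on $Q$. Its imaginary part is bounded and vanishes on $(0,\infty)$ outside a discrete set. Isolated singularities of bounded harmonic functions are removable, so $\tilde\ell_p$ extends by reflection to the right half-plane and is real on $(0,\infty)$. It is also analytic along $i[0,\infty)$ and, by (10), wherever $y$ is large.

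Thus $u_p=\tilde\ell_p-\operatorname{Log}z$ is holomorphic with bounded imaginary part in the sector $-\pi/4<\arg z<3\pi/4$, for large $|z|$. By (9) and (10), $u_p(iy)\to0$. Vitali's theorem, applied to $u_p(rz)$ as $r\to\infty$, shows that $u_p(z)\to0$ and $zu_p'(z)\to0$ uniformly as $z\to\infty$ in $\overline Q$. The same holds for $q$.

Integrate $(\tilde\ell_q-\tilde\ell_p)\,d\tilde\ell_q$ around the boundary of $Q\cap\{|z|<r\}$. The form is real on the real axis, and the arc contributes $o(1)$. On the imaginary axis substitute $\beta=b_q(y)$. This gives
$$\operatorname{Im}\int_0^\infty\big[\ell_q(i\beta)-\ell_p(i\psi(\beta))\big]d\ell_q(i\beta)=0 .$$
Adding this to (13) proves (12). ∎

To finish, note that by Lemma 7 every increment of $\ell_p$ up the ray $i(0,\infty)$ lies in $Q$. A product of two elements of $Q$ has positive imaginary part.

Take $\tau=0$ in (12). The first integral vanishes, and the second term is negative because $\psi(\beta)>\beta$. Hence $\kappa_q>\kappa_p$.

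Take $\tau=\delta$. The first integral is positive, and so is the second term, because $\psi(\beta)<\beta+\delta$. Hence $m\log(\kappa_q/\kappa_p)<\delta$.

By (7), this proves Theorem 2. ∎

## 4. Proof of Theorem 3

Now let $m\to\infty$, so that $a\to\infty$. The objects $U_p$, $\sigma$, $\psi$ and $\delta$ do not depend on $m$. Constants in this section depend only on $p$ and $q$.

**Lemma 10.** For large $m$ we have $a^{2/3}h_p(\zeta)\le C(1+|\zeta|)^{2/3}$ in $G_p$. Moreover $a^{2/3}h_p$ converges, uniformly on bounded subsets of $\overline{U_p}$, to a function $k_p$ that is positive and harmonic in $U_p$ and vanishes on $\partial U_p$.

*Proof.* Let $S=\{\alpha\ge0,\ \beta\le0\}$. Let $h^0$ be the bounded harmonic function on $\{\alpha>-1\}\setminus S$ with boundary values $\pi/2$ on $\alpha=-1$ and $0$ on $\partial S$. Extend it by $0$ on $S$. Opening the corner by $\zeta^{2/3}$ and reflecting gives
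$$h^0(\zeta)=c_0\operatorname{Im}\zeta^{2/3}+O(|\zeta|^{4/3})\qquad(\zeta\to0,\ 0<\arg\zeta<3\pi/2),$$
with $c_0>0$. Away from the corner, $\nabla h^0$ is bounded. Hence $h_a^0(\zeta)=h^0(\zeta/a)$ satisfies
$$a^{2/3}h_a^0\le C\operatorname{dist}(\zeta,S)^{2/3},\qquad a^{2/3}h_a^0\to k^0, \tag{14}$$
where $k^0=c_0\operatorname{Im}\zeta^{2/3}$ off $S$ and $k^0=0$ on $S$.

Extend $h_p$ by $0$ on the teeth. Then both $h_p$ and $h_a^0$ are subharmonic in $\{\alpha>-a\}$. With $\mu=\sup_Sh_p$, the maximum principle gives $h_p\le h_a^0+\mu$.

There are $r>0$ and $\theta\in(0,1)$, depending only on $p$, such that the teeth cover at least a fraction $\theta$ of every disc of radius $r$ centred in $S$. For $a>r$, the sub-mean value inequality and (14) give
$$\mu\le(1-\theta)\big(\mu+Ca^{-2/3}\big).$$
Thus $\mu\le Ca^{-2/3}$.

In the other direction, the teeth lie within distance $\pi/2$ of $S$. So (14) and the maximum principle in $G_p$ give $h_a^0-h_p\le Ca^{-2/3}$. Altogether,
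$$a^{2/3}|h_p-h_a^0|\le C .$$

This proves the stated bound. By interior estimates and local barriers at $\partial U_p$, the family $a^{2/3}h_p$ is precompact on bounded subsets of $\overline{U_p}$. Every subsequential limit is nonnegative, harmonic in $U_p$, zero on $\partial U_p$, and differs from $k^0$ by a bounded function.

The difference of two such limits is bounded and harmonic with zero boundary values, so it vanishes. Hence the whole family converges. The limit is unbounded, so it is not identically zero, and is therefore positive in $U_p$. ∎

Multiply (12), with $\tau=\delta$, by $a^{4/3}$. We check that dominated convergence applies.

In a neighbourhood of fixed small width of $\sigma\cup i[0,\infty)$, the boundary of $U_p$ is a uniformly smooth arc of $\partial K$. Interior and boundary estimates for harmonic functions, together with Lemma 10, give in a smaller such neighbourhood
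$$a^{2/3}|\ell_p'|=a^{2/3}|\nabla h_p|\le C(1+|\zeta|)^{2/3},\qquad a^{2/3}\nabla h_p\to\nabla k_p .$$
The same holds for $q$.

For $\zeta\in\sigma$ and $\beta\to-\infty$, the point $\zeta+i\delta$ lies within $O(e^\beta)$ of $\sigma$, where $h_p=0$. Thus the first rescaled integrand is $O((1+|\beta|)^{4/3}e^{\beta})$. By (11), the second is $O((1+\beta)^{4/3}e^{-2\beta/q})$. Both bounds are uniform in $m$.

So both rescaled terms converge. The limit of the second is nonnegative. The limit of the first is
$$\int_\sigma k_p(\zeta+i\delta)\,|\nabla k_q(\zeta)|\,|d\zeta|,$$
which is positive by Hopf's lemma. Since $a\sim\pi m/2$, formulas (7) and (12) give a constant $\gamma_{p,q}>0$ with
$$\log\frac{c(p)}{\Lambda_m(p)}-\log\frac{c(q)}{\Lambda_m(q)}=\big(\gamma_{p,q}+o(1)\big)m^{-1/3}.$$
Taking one exponent equal to $2$ shows that
$$\gamma(p)=\lim_{m\to\infty}m^{1/3}\log\frac{c(p)}{\Lambda_m(p)}$$
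exists for every $p$, with $\gamma(2)=0$. For $p<q$ we have $\gamma(p)-\gamma(q)=\gamma_{p,q}>0$. This proves Theorem 3. ∎

## 5. Proof of Theorem 4

By Ganzburg's theorems quoted in Section 1, it suffices to prove $\limsup P_\lambda\le E$ when $q<\infty$.

Let $T$ have spectrum in $\lambda V$. Put $u(x)=T(x/\lambda)$ and $\Pi=[-\pi\lambda,\pi\lambda]^m$, and normalize $\|u\|_{L^p(\Pi)}=1$. Then $P_\lambda$ is the supremum of $\|Du\|_{L^q(\Pi)}$ over all such $u$. The non-sharp Bernstein–Nikolskii inequality [G, §1] shows that all derivatives of $u$ of order at most $N$ have $L^q(\Pi)$ norm at most $C$, uniformly in $u$ and in large $\lambda$.

Choose a Schwartz function $\chi$ with spectrum in $V$ and $\|\chi\|_q=1$. For $0<\varepsilon<1$ and $y\in\Pi$, put
$$\chi_\varepsilon(x)=\varepsilon^{m/q}\chi(\varepsilon x),\qquad f_y(x)=u(x)\chi_\varepsilon(x-y).$$
Then $f_y\in PW^p((1+\varepsilon)V)$, so by scaling
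$$\|Df_y\|_q\le E_\varepsilon\|f_y\|_p,\qquad E_\varepsilon=(1+\varepsilon)^{N+m/p-m/q}E . \tag{15}$$

We average (15) over $y$ in $L^q$. If $w$ is $2\pi\lambda$-periodic in each variable and $\eta\in L^q(\mathbb R^m)$, then
$$\int_\Pi\int_{\mathbb R^m}|w(x)\eta(x-y)|^q\,dx\,dy=\|w\|_{L^q(\Pi)}^q\|\eta\|_q^q .$$
Each derivative of $\chi_\varepsilon$ of positive order has $L^q$ norm $O(\varepsilon)$. With $r=\min(1,q)$, the Leibniz rule therefore gives
$$\|Du\|_{L^q(\Pi)}^r\le\Big(\int_\Pi\|Df_y\|_q^q\,dy\Big)^{r/q}+C\varepsilon^r . \tag{16}$$

Put $X_\lambda(x)=\sum_{k\in\mathbb Z^m}|\chi_\varepsilon(x+2\pi\lambda k)|^p$. Then $\|f_y\|_p^p=\int_\Pi|u(x)|^pX_\lambda(x-y)\,dx$. Since $q/p\ge1$ and $|u|^p\,dx$ is a probability measure on $\Pi$, Minkowski's integral inequality gives
$$\Big(\int_\Pi\|f_y\|_p^q\,dy\Big)^{p/q}\le\|X_\lambda\|_{L^{q/p}(\Pi)} . \tag{17}$$
For fixed $\varepsilon$, the terms of $X_\lambda$ with $k\ne0$ sum to $O(\lambda^{-j})$ on $\Pi$, for every $j$. So the right side of (17) tends to $\|\chi_\varepsilon\|_q^p=1$ as $\lambda\to\infty$.

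Combining (15)–(17) gives $\limsup_{\lambda\to\infty} P_\lambda^r\le E_\varepsilon^r+C\varepsilon^r$. Letting $\varepsilon\to0$ completes the proof. ∎
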